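\documentclass[11pt]{amsart}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\disc}{\mathbb D}
\newcommand{\rr}{\mathbf r}
\newcommand{\rh}{\hat{\mathbf r}}
\newcommand{\NN}{\mathbf N}
\newcommand{\vv}{\mathbf v}
\newcommand{\zz}{\mathbf z}
\newcommand{\ff}{\mathbf f}
\newcommand{\tg}{\mathbf t}
\newcommand{\ee}{\mathbf e}
\newcommand{\dd}{\mathbf d}
\newcommand{\FF}{\mathbf F}
\newcommand{\MM}{\mathbf M}
\newcommand{\et}{\boldsymbol\eta}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\kil}{\mathfrak e}
\newcommand{\II}{\mathrm{I\!I}}
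\newcommand{\Op}{\mathrm{Op}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Isometric Immersions and the Motion of Unstretchable Sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The motion of an unstretchable sheet is a geodesic of the kinetic energy on the space of isometric immersions of a planar domain into $\R^3$. We prove local well-posedness for smooth, uniformly convex sheets with a free edge and no planar points, under a sign condition: the tension across each ruling is positive at its two Gauss--Legendre points, with the natural rate of vanishing where the rulings shrink to a point. The sign condition is sharp, since generic smooth data with a negative tension at one such point admit no smooth solution on any time interval. In the last part we turn to flags clamped to a pole, and answer the local existence question of Bauer, M\o ller-Andersen and Preston in the negative for motions that are smooth near the pole.
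\end{abstract}
\maketitle

\section{Introduction}

In this article we study the initial value problem for a sheet that bends freely but cannot be stretched. If the sheet is cut in the shape of $\Omega\subset\R^2$, its configurations are the isometric immersions $\rr\colon\Omega\to\R^3$, and its motions are the geodesics of the $L^2$-metric. With a free edge they satisfy
\begin{equation}\label{main}
\rr_{tt}=\dv(\sigma\nabla\rr),\qquad \rr_i\cdot\rr_j=\delta_{ij}\quad\text{in }\Omega,\qquad\qquad \sigma\nu=0\quad\text{on }\partial\Omega .
\end{equation}
Here $\rr_i=\partial\rr/\partial p^i$, $\dv(\sigma\nabla\rr)=\partial_i(\sigma^{ij}\rr_j)$, and $\nu$ is the outer normal. The symmetric matrix $\sigma$ is the stress. Like the pressure of an incompressible fluid, it is an unknown that enforces the constraint.

\subsection{Geodesic equations for constrained materials}
Arnold~\cite{Arn} recognized the Euler equations as a geodesic equation, and Ebin and Marsden~\cite{EM} turned this into an existence theory. For a fluid with a free surface, well-posedness holds under the Taylor sign condition on the pressure~\cite{Wu,Lin} and can fail without it~\cite{Ebi}.

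The one-dimensional version of \eqref{main} describes an inextensible string. After early work of Reeken~\cite{Ree}, local existence was proved by Preston~\cite{Pre} for whips, and by Iguchi and Takayama for hanging and for closed strings~\cite{IT1,IT2}; see \cite{SV} for generalized solutions. In the absence of gravity the tension of a string is nonnegative by the maximum principle.

Much less is known for sheets. Guven, Hanna and M\"uller~\cite{GHM} found steadily rotating conical solutions, and Wen et al.~\cite{WMDF} derived a one-dimensional dynamic model for developable surfaces with bending stiffness. The closest work is that of Bauer, M\o ller-Andersen and Preston~\cite{BMP}, who consider a square clamped to a pole along one edge. They parametrize these flags by two functions of one variable and derive the geodesic equation. They leave open both the solvability of the equations for the stress and the local existence of geodesics, and they point out that a loss of derivatives rules out the method of Ebin and Marsden. To our knowledge, existence has not been proved for any open set of initial data, either for flags or for \eqref{main}.

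\subsection{Contributions of the article}
Let $\partial\Omega$ be smooth with positive curvature, and suppose that $\rr$ has no planar points. Then $\Omega$ is foliated by straight rulings $I$, which shrink to points at two tips. We show that the position and the velocity determine a unique smooth stress (Proposition~\ref{stress}). Let $T_\pm$ be the tension across $I$ at its two Gauss--Legendre points, which lie at distance $|I|/(2\sqrt3)$ from the midpoint. Our main results are the following.
\begin{itemize}
\item If $T_\pm\ge c|I|^2$ on all rulings at $t=0$, for some $c>0$, then \eqref{main} has a unique smooth local solution, and it depends smoothly on the data (Theorem~\ref{wellposed}). There is no smallness or symmetry assumption.
\item Among the smooth data for which $T_+$ or $T_-$ is negative somewhere, only a meagre set admits a smooth solution on any interval $[0,T]$ (Theorem~\ref{illposed}). In contrast to strings, both signs occur without external forces (Proposition~\ref{examples}).
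\item For every regular upturned flag in the sense of \cite{BMP}, there is an open dense set of initial velocities for which no geodesic exists that is smooth near the pole (Theorem~\ref{flagthm}). As in \cite{BMP}, flags are assumed here to have no open planar part.
\end{itemize}

The first two results rest on the observation that the relevant integrands are cubic polynomials along each ruling, so that two-point Gauss quadrature is exact. To leading order the sheet therefore behaves like two strings running through the Gauss points. At the tips the equation degenerates, but there the two strings join to form one smooth loop. On this loop the linearized equation factors into two transport equations for a Dunkl-type operator~\cite{Dun}, whose square is a multiple of the Laplacian of $S^3$. This gives energy estimates of all orders, and the Nash--Moser theorem~\cite{Ham} then applies. Theorem~\ref{illposed} is in the spirit of the nonlinear Lax--Mizohata theorems of \cite{Met,NT}; we prove it directly. Theorem~\ref{flagthm} comes from unique continuation away from the pole.

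\subsection{Future directions}
We do not treat free sheets with corners or planar points, nor borderline data with $T_\pm\ge0$, nor the effect of wind. Uniform gravity only adds a free fall to the solutions of \eqref{main}. Theorem~\ref{flagthm} shows that an existence theory for flags must use a weaker notion of solution or a different attachment. It does not decide the case of a flag that may swivel about its pole.

\section{The space of curved sheets}\label{sec:space}
In this section we construct global coordinates on the configuration space (Theorem~\ref{chart}) and describe its tangent space (Proposition~\ref{tangent}). Until Section~\ref{sec:flags}, $\Omega$ is a compact convex set whose boundary is smooth and has positive curvature, and smooth means $C^\infty$ up to the boundary.

We use Hamilton's category of smooth tame maps~\cite[Part II]{Ham}. It contains nonlinear differential operators, integration, composition, inversion of diffeomorphisms, and the solution operators of linear ODEs. It also contains the linear maps $sf(s)\mapsto f$ and $f(s^2)\mapsto f$ given by the lemmas of Hadamard and Whitney. If a smooth tame family of linear maps has a continuous tame inverse, then the inverse is smooth tame~\cite[II.3.1.1]{Ham}.

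\begin{definition}
A \emph{curved sheet} is a smooth isometric immersion $\rr\colon\Omega\to\R^3$ whose second fundamental form $\II$ with respect to $\NN=\rr_1\times\rr_2$ has positive trace $H$. We denote the set of curved sheets by $\cS$.
\end{definition}

Up to a reflection of $\R^3$, these are all the smooth isometric immersions without planar points.

\subsection{A characterization for curved sheets}
For $\phi\in\R$ put $n=(\cos\phi,\sin\phi)$ and $\tau=(-\sin\phi,\cos\phi)$. Let $h(\phi)=\max_{p\in\Omega}p\cdot n$, and define
\[
\varpi(x,\phi)=\tfrac{1+x}2\,h(\phi)-\tfrac{1-x}2\,h(\phi+\pi),\qquad q(x,\phi)=\varpi n+\varpi_\phi\tau .
\]
The oriented lines that meet $\Omega$ are the lines $\{p\cdot n=\varpi\}$ with $|x|\le1$. The point $q$ lies on the line. It also lies in $\Omega$, being a convex combination of the boundary points with normals $\pm n$. The chord cut out by the line is
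\[
\{\varpi n+(\gamma+\delta y)\tau:\ y^2\le1-x^2\},
\]
where $\gamma$ and $\delta>0$ are smooth on $[-1,1]\times\R$. Indeed, near $x=\pm1$ the Morse lemma gives the $\tau$-coordinates of the endpoints as $Y(\phi,\pm\sqrt{1-x^2})$, with $Y(\phi,s)$ smooth and $Y_s\ne0$, and we apply Whitney's lemma to the even and odd parts of $Y$.

Now substitute a smooth function $\phi=\phi(x)$. On the closed unit disc $\disc$ define
\[
\Psi(x,y)=\varpi n+(\gamma+\delta y)\tau,\qquad \ell(x,p)=p\cdot n-\varpi,\qquad \varrho=\Psi_x\cdot n=-\ell_x(x,\Psi).
\]
The Jacobian of $\Psi$ is $J=\delta\varrho$. Both $\varrho$ and $J$ are affine in $y$.

\begin{theorem}[Manifold structure]\label{chart}
Curved sheets correspond bijectively to triples $(G,\phi,\kappa)$, where $G\colon\R^2\to\R^3$ is an affine isometry, $\phi\in C^\infty([-1,1])$ is taken modulo $2\pi$ and satisfies $\varrho>0$ on $\disc$, and $\kappa\in C^\infty([-1,1])$ is positive. The map $\Psi\colon\disc\to\Omega$ is a diffeomorphism, and $\rr(p)=\rh(x(p),p)$, where the affine isometries $\rh(x,\cdot)$, with unit normals $\NN(x)$, solve
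\begin{equation}\label{rolling}
\rh_x=\kappa\ell\,\NN,\qquad \rh(0,\cdot)=G .
\end{equation}
Moreover $\II=(\kappa/\varrho)\,n\otimes n$. In particular $\cS$ is a tame Fr\'echet manifold.
\end{theorem}

\begin{proof}
Given a triple, $\Psi$ is a local diffeomorphism that maps interior to interior and boundary to boundary. It is thus a covering of $\Omega$, hence a diffeomorphism. Equation \eqref{rolling} is a linear ODE once we add $\NN'=-\kappa n^i\rh_i$, and it preserves orthonormality. Since $\ell(x(p),p)=0$ and $\nabla x=n/\varrho$, we get $\rr_i=\rh_i$ and $\rr_{ij}=(\kappa/\varrho)n^in^j\NN$.

Conversely let $\rr\in\cS$. Then $\II=H\,n\otimes n$ for a smooth angle $\phi(p)$. It is classical that the integral curves of $\tau$ are chords of $\Omega$, along which $\nabla\rr$ is constant. Define $x(p)$ by $p\cdot n=\varpi(x,\phi(p))$; it is constant on these chords. Write $\nabla\phi=kn$ and $s=(p-q)\cdot\tau$. Then
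\[
\varpi_x\nabla x=(1+ks)\,n .
\]
Differentiating $\tau\cdot\nabla\phi=0$ in the direction $n$ gives $k_s=k^2$ along each chord, so $(1+ks)_s=k(1+ks)$. As $s=0$ at the point $q$ of the chord, $1+ks>0$. Thus $\nabla x$ is a positive multiple of $n$.

Let $\vartheta$ be the angle of $\nu$. Where $\tau$ is tangent to $\partial\Omega$, the derivative of $\phi$ along $\partial\Omega$ vanishes, while that of $\vartheta$ is positive. So $\vartheta-\phi$, whose total increase is $2\pi$, meets $\pi\mathbb Z$ exactly twice. We have $x=\pm1$ at these two points, and $x$ is strictly monotone on both arcs between them. Each level set of $x$ is therefore a single chord. It follows that $\phi$ and $\nabla\rr$ are smooth functions of $x$, and that $\varrho=|\nabla x|^{-1}>0$. Finally $\frac{d}{dx}\rr_i=H\varrho\, n^i\NN$, so $\kappa=H\varrho$ depends only on $x$. The first order Taylor polynomial $\rh(x,\cdot)$ of $\rr$ along the chord satisfies \eqref{rolling}.
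\end{proof}

We call the chords $I_x$ the \emph{rulings}, and we use $\Psi$ to identify functions on $\Omega$ with functions on $\disc$.

\subsection{Functions that are affine along the rulings}
Let
\[
\cA=\{a(x)+y\,b(x):a,b\in C^\infty([-1,1])\},\qquad e(x)=\tfrac13(1-x^2),\qquad\Gamma=\{y^2=e(x)\},
\]
and let $\Pi$ be the $L^2(\disc)$-orthogonal projection onto the functions that are affine in $y$. On each vertical chord $y^2-e$ is a multiple of the second Legendre polynomial. Thus the ellipse $\Gamma$ consists of the Gauss points, and $\Pi f=f$ on $\Gamma$ whenever $f$ is quadratic in $y$. Define
\[
f\circ g=\Pi(fg),\qquad f,g\in\cA .
\]
By Whitney's lemma, restriction to $\Gamma$ is a tame ring isomorphism $(\cA,\circ)\to C^\infty(\Gamma)$, and we identify the two rings. In particular, an element of $\cA$ that is positive on $\Gamma$ has an inverse and a square root in $(\cA,\circ)$.

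\subsection{The tangent space}
Let $T_\rr$ be the space of smooth $\zz\colon\Omega\to\R^3$ with $\rr_i\cdot\zz_j+\rr_j\cdot\zz_i=0$. It is known that such fields are affine along the rulings~\cite{HLP,BMP}. We need a description that is valid up to the tips.

Let $\kil$ be the space of Killing fields of $\R^2$, and put $L=\kappa\ell$. For $w\in\cA$ let $\hat w(x,\cdot)$ be the affine function on $\R^2$ that equals $w$ on $I_x$ and whose gradient is parallel to $\tau$. Given $(w,\xi)\in\cA\oplus\kil$, let $U\colon[-1,1]\to\kil$ be the solution of $U_x=\hat w\nabla L-L\nabla\hat w$ whose mean over $\disc$ is $\xi$. Here $\nabla$ acts on $p$ at fixed $x$. Define
\begin{equation}\label{Edef}
E(w,\xi)=w\NN+U^i(x,\Psi)\,\rr_i\in\cA^3 .
\end{equation}

\begin{proposition}\label{tangent}
The maps $E$ and $(\dot G,\dot\phi,\dot\kappa)\mapsto\dot\rr$ are bijections onto $T_\rr$. The resulting correspondence between $(\dot G,\dot\phi,\dot\kappa)$ and $(w,\xi)$ is smooth tame in both directions.
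\end{proposition}

\begin{proof}
Write a variation of $\rh$ as $U^i\rr_i+W\NN$, with $U(x,\cdot)\in\kil$ and $W(x,\cdot)$ affine. Its restriction to $I_x$ is $\dot\rr$, because $\rh_x=0$ there. Since $\dot\NN=-W_i\rr_i$, the linearization of \eqref{rolling} is
\[
U_x=W\nabla L-L\nabla W,\qquad W_x+U\cdot\nabla L=\dot L=\dot\kappa\,\ell+\kappa\dot\phi\,(p-q)\cdot\tau .
\]
Thus $(\dot G,\dot\phi,\dot\kappa)$ corresponds exactly to the solutions $(U,W)$ of the first equation for which $W_x+U\cdot\nabla L$ vanishes at $q$. Write $W=\hat w+\beta(x)\ell$. The first equation does not involve $\beta$, so $\dot\rr=E(w,\xi)$. Since $\ell(x,q)=0$ and $\ell_x(x,q)<0$, the condition at $q$ determines $\beta$ algebraically from $\hat w_x$ and $U$. This gives the correspondence.

Clearly $E$ is injective. If $\zz=V^i\rr_i+w\NN\in T_\rr$, then $\sym\nabla V=w\,\II$. The Saint-Venant compatibility condition and the Codazzi equations give $\cof\II:\nabla^2w=0$, that is, $w\in\cA$. Then $\zz-E(w,0)$ is a tangential element of $T_\rr$, and so equals $E(0,\xi)$ for some $\xi$.
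\end{proof}

\section{The kinetic energy}
In this section we construct the orthogonal projection onto $T_\rr$ for the metric $\langle\zz,\zz\rangle=\int_\Omega|\zz|^2$, and we identify its kernel. For $\zz\in T_\rr$ the function $J|\zz|^2$ is cubic in $y$, and hence
\[
\langle\zz,\zz\rangle=\int_{-1}^1\sqrt{1-x^2}\,\sum_\pm\big(J|\zz|^2\big)\big(x,\pm\sqrt{e(x)}\big)\,dx .
\]
The kinetic energy is thus exactly that of a closed string along $\Gamma$. We first introduce Sobolev spaces adapted to it.

\subsection{A calculus on the three-sphere}
Let $(x,y_1,y_2,y_3)$ be the coordinates of $S^3\subset\R^4$, and lift functions on $\disc$ by setting $y=y_1$. The volume of $S^3$ projects to a multiple of the area of $\disc$. Let $\|\cdot\|_m$ be the norm of $H^m(S^3)$. By Whitney's lemma and the Sobolev inequality, $\|f\|_m\lesssim|f|_{C^m(\disc)}\lesssim\|f\|_{2m+2}$. On each sphere $\{x=\text{const}\}$ the operator $\Pi$ is the projection onto spherical harmonics of degree at most one. It is therefore a weighted average of rotations. In particular it commutes with the Laplacian $\Delta$ of $S^3$ and is bounded on every $H^m$.

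Define $\cD=\Pi(x\partial_y-y\partial_x)$ on $\cA$. It is skew-symmetric in $L^2(\disc)$, and
\begin{align*}
\cD(a+yb)&=xb-eb'-ya',\\
3\cD^2(a+yb)&=(1-x^2)a''-3xa'+y\big((1-x^2)b''-5xb'-3b\big)=\Delta(a+yb).
\end{align*}
The coefficient of $\partial_x$ in $\cD$ is $-y\,\circ$. In the angle $\vartheta$ on $\Gamma$ one finds the Dunkl form $\sqrt3\,\cD w=w'+\cot\vartheta\,(w(\vartheta)-w(-\vartheta))$. The operator $\Lambda=1+\cD$ satisfies $\Lambda^*\Lambda=\Lambda\Lambda^*=1-\Delta/3$, so it is invertible and we may take $\|w\|_m=\|\Lambda^mw\|_0$. The kernel of $\cD$ consists of the constants. We let $\cD^{-1}$ be zero on constants and the inverse of $\cD$ on their orthogonal complement.

In what follows $u$ is a point of $\cS$ or $T\cS$, and $|u|_m$ is the $C^m$-norm of its coordinates. All coefficients are smooth tame functions of $u$, and adjoints refer to $L^2(\disc)$.

\begin{definition}
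A smooth tame family $P(u)$ of linear maps between finite sums of copies of $\cA$ and $\R$ has \emph{order $k$} if, locally in $u$, there is an $s$ such that for all large $m$
\begin{equation}\label{order}
\|Pw\|_m\le C_m\big(\|w\|_{m+k}+|u|_{m+s}\|w\|_0\big).
\end{equation}
We write $\Op^k$ for any such family.
\end{definition}

Orders add under composition, by the interpolation inequality
\begin{equation}\label{interp}
|u|_j\|w\|_l\lesssim|u|_{j+l-m}\|w\|_m+|u|_{j+l}\|w\|_0,\qquad l\le m\le j+l .
\end{equation}
The operators $f\circ$ and the reflection $y\mapsto-y$ satisfy \eqref{order} with $k=0$ for all $m\ge0$. Near the tips, a first derivative in $x$ has order two in general. The next lemma shows that symmetry prevents this loss for the operators that we need.

\begin{lemma}\label{calculus}
\begin{enumerate}
\item[(a)] For $f\in\cA$, the commutator $[\cD,f\circ]$ satisfies \eqref{order} with $k=0$ for all $m\ge0$.
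\item[(b)] Let $X$ be a smooth vector field on $\disc$, tangent to $\partial\disc$, with $X^1\in\cA$. Then $X^1=-y\circ c$ with $c\in\cA$, and $\Pi\,X\cdot\nabla=c\circ\cD+\Op^0$ on $\cA$.
\item[(c)] Let $S$ be a smooth symmetric matrix field on $\disc$ that annihilates the normal of $\partial\disc$, with $S^{11}\in\cA$. Then $S^{11}=y\circ y\circ\mu$ with $\mu\in\cA$, and $\Pi\dv S\nabla=\mu\circ\cD^2+\Op^1$ on $\cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
All these operators act on $w=a+yb$ as ordinary differential operators on the pair $(a,b)$, with smooth coefficients. The inner product has weight $2\sqrt{1-x^2}\operatorname{diag}(1,e)$. We make two observations about such an operator $P$.

First, suppose that $P=(P_{ij})$ contains no derivatives and that $P^*$ has smooth coefficients. Then $P_{12}/e$ is smooth, and
\[
Pw=(P_{11}+yP_{21})\circ a+(P_{22}+yP_{12}/e)\circ(yb).
\]
As $a$ and $yb$ are the even and odd parts of $w$, the bound \eqref{order} holds with $k=0$ for all $m\ge0$.

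Second, suppose that $P$ is symmetric and contains at most first derivatives. We claim that it has order one. Symmetry forces its derivative part to be $g(x)(ya'-eb')$ with $g$ smooth. Here $ya'-eb'$ is the reflection of $\cD w-xb$. It thus suffices to show that $\|b\|_m\lesssim\|yb\|_{m+1}$. By rotational symmetry the right side controls the $H^{m+1}$-norm of $b\vec y$, where $\vec y=(y_1,y_2,y_3)$. This is enough away from $x=\pm1$. Near these points $\vec y$ is a coordinate, and $b(\vec y)=\int_0^1s^2\dv(b\vec y)(s\vec y)\,ds$. The claim follows from Minkowski's inequality, since dilation by $s$ has norm at most $s^{-3/2}$ on $H^m$ of a ball.

Part (a) follows from the first observation, since $f\circ$ commutes with $y\circ$. In (b), $X^1$ vanishes at $(\pm1,0)$, so it is divisible by $y$ in $C^\infty(\Gamma)$. The operator $\Pi X\cdot\nabla-c\circ\cD$ contains no derivatives. Its adjoint has smooth coefficients, because tangency removes the boundary term. In (c), we have $x^2S^{11}=y^2S^{22}$ on $\partial\disc$. Hence both coefficients of $S^{11}$ vanish at $x=\pm1$, and $S^{11}$ is divisible by $e=y\circ y$. The operator $\Pi\dv S\nabla-\cD(\mu\circ\cD)$ is symmetric and contains no second derivatives. Now apply the second observation and (a).
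\end{proof}

\subsection{The orthogonal projection and the stress}
Write $E(w,\xi)=w\NN+K(w,\xi)$. The primitives of $g(x)a$ and $g(x)b$ with mean zero are $-\cD^{-1}(gya)$ and $-\cD^{-1}(gyb)$. Expanding $U$ in a basis of $\kil$, we see that $K$ is the sum of the map $\xi\mapsto\xi^i\rr_i$ and of finitely many maps $w\mapsto f\circ\cD^{-1}(g\circ w_*)$, where $w_*$ is the even or the odd part of $w$. Hence $K$ and $K^*$ have order $-1$ and are bounded on $L^2$.

\begin{proposition}\label{stress}
Let $M=E^*(J\circ)E$ and $M_0(w,\xi)=(J\circ w,\xi)$. Then $M^{-1}=M_0^{-1}+\Op^{-1}$, and the orthogonal projection onto $T_\rr$ is the smooth tame map
\[
Q\ff=EM^{-1}E^*\Pi(J\ff).
\]
A smooth field $\ff$ satisfies $Q\ff=0$ if and only if $\ff=\dv(\sigma\nabla\rr)$ for a smooth symmetric $\sigma$ with $\sigma\nu=0$. This $\sigma$ is unique, and it is a smooth tame function of $(\rr,\ff)$.
\end{proposition}

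\begin{proof}
The quadratic form of $M$ is $\int_\Omega|E(w,\xi)|^2\gtrsim\|w\|_0^2+|\xi|^2$. Also $M=M_0+\Op^{-1}$, and $M_0^{-1}$ has order zero. By the Fredholm alternative $M$ is invertible on $H^m$ for all large $m$. For $\zeta=(w,\xi)$ we have $\|\zeta\|_0\lesssim\|M\zeta\|_0$ and
\[
\|\zeta\|_m\lesssim\|M\zeta\|_m+\|\zeta\|_{m-1}+|u|_{m+s}\|M\zeta\|_0 .
\]
Interpolation absorbs $\|\zeta\|_{m-1}$, so $M^{-1}$ has order zero. Then $M^{-1}-M_0^{-1}=M_0^{-1}(M_0-M)M^{-1}$ has order $-1$. The formula for $Q$ follows from $T_\rr\subset\cA^3$.

Integration by parts shows that $\dv(\sigma\nabla\rr)=(\dv\sigma)^i\rr_i+(\sigma:\II)\NN$ is orthogonal to $T_\rr$. Conversely let $Q\ff=0$. The planar field $A^i=\ff\cdot\rr_i$ is orthogonal to $\kil$. The traction problem of linear elasticity on the fixed domain $\Omega$ therefore gives a smooth symmetric $\sigma_0$, tame in $A$, with $\dv\sigma_0=A$ and $\sigma_0\nu=0$. All other solutions are $\sigma_0+\cof\nabla^2\psi$, where the Airy function $\psi$ vanishes with its gradient on $\partial\Omega$. We have $\ff-\dv(\sigma_0\nabla\rr)=g\NN$ with $\Pi(Jg)=0$. The remaining equation $H\psi_{\tau\tau}=g$ reads
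\[
\psi_{yy}=(\delta/\kappa)\,Jg\quad\text{on }\disc .
\]
Integrate twice from $y=0$, and subtract the element of $\cA$ with the same values on $\partial\disc$, which exists by Whitney's lemma. This gives the only solution that vanishes on $\partial\disc$. Since $\Pi\psi_{yy}=0$, also $\psi_y$ vanishes at both ends of each chord. Thus $\nabla\psi=0$ on the boundary.
\end{proof}

\section{The geodesic equation}
In this section we state and prove the main results on \eqref{main}. We call $u=(\rr,\vv)\in T\cS$ a \emph{state}. Let $\rr''$ be the second derivative of some curve in $\cS$ with this position and velocity, say the straight line in coordinates. By Proposition~\ref{tangent}, changing the curve changes $\rr''$ by an arbitrary element of $T_\rr$. By Proposition~\ref{stress}, equation \eqref{main} is thus equivalent on $\cS$ to
\begin{equation}\label{spray}
\rr_{tt}=(1-Q)\rr'' .
\end{equation}
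In coordinates this is $u_t=F(u)$ for a smooth tame vector field $F$ on $T\cS$, and $\sigma$ is a smooth tame function of $u$.

Time derivatives of functions of the state will be understood as derivatives along $F$. Through every state there is a polynomial curve, depending smoothly on the state, that solves $u_t=F(u)$ to any given order at $t=0$. Identities derived for solutions and their variations therefore hold at every state.

For any curve in $\cS$ we have $\rr_t=\rh_t$ on $I_x$, and $\partial_tx=\ell_t/\varrho$ at fixed $p$. By \eqref{rolling},
\begin{equation}\label{accel}
\rr_{tt}=\rh_{tt}+\frac{\kappa\ell_t^2}{\varrho}\,\NN .
\end{equation}
Write $\rh_{tt}=A^i\rr_i+B\NN$, where $A$ and $B$ are affine in $p$, and put $\sigma_{nn}=n\cdot\sigma n$. On each ruling \eqref{main} becomes
\begin{equation}\label{balance}
\dv\sigma=A,\qquad\sigma_{nn}=\varrho B/\kappa+\ell_t^2 .
\end{equation}
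In particular $\sigma_{nn}$ is quadratic in $y$.

\begin{definition}
Let $T_\pm(x)$ be the values of $\sigma_{nn}$ at the Gauss points $p_\pm=\Psi(x,\pm\sqrt{e(x)})$. A state is \emph{taut} if $T_\pm(x)\ge c|I_x|^2$ for some $c>0$ and all $x$. It is \emph{slack} if $T_+$ or $T_-$ is negative somewhere.
\end{definition}

\begin{remark}[Mechanical interpretation]
By Gauss quadrature, the normal stress on $I_x$ has the same resultant and the same moment as the two forces $\frac12|I_x|T_\pm$ applied at $p_\pm$. So both $T_\pm$ are positive exactly when the resultant pulls and acts within the central fraction $1/\sqrt3$ of the ruling.
\end{remark}

\begin{theorem}[Well-posedness for taut data]\label{wellposed}
The taut states form an open subset of $T\cS$. For each of them there are a neighborhood and a time $T>0$ such that, for all initial data in this neighborhood, \eqref{main} has exactly one solution $(\rr,\sigma)\in C^\infty([-T,T]\times\Omega)$. The solution is a smooth tame function of the data.
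\end{theorem}

\begin{theorem}[Nonexistence for generic slack data]\label{illposed}
The slack states form an open subset of the Baire space $T\cS$. Those that are the initial data of a solution of \eqref{main} in $C^\infty([0,T]\times\Omega)$, for some $T>0$, form a meagre set.
\end{theorem}

Before proving the theorems we check that both kinds of data exist.

\subsection{The sign of the tension}
We begin by computing the wave operator in the coordinates $(x,y)$. Let $D_t$ be the time derivative at fixed $p$. For functions on $\disc$, a subscript $t$ denotes the time derivative at fixed $(x,y)$.

\begin{lemma}\label{wave}
The function $\Theta=\sigma_{nn}/(\varrho y)^2$ is smooth on $\Gamma$, and is a smooth tame function of the state. There is a $c\in\cA$ such that, for time-dependent $f\in\cA$,
\begin{equation}\label{box}
\Pi\big[J(D_t^2f-\dv\sigma\nabla f)\big]=J\circ\big(f_{tt}+2c\circ\cD f_t+(c\circ c-\Theta)\circ\cD^2f\big)+\Op^0f_t+\Op^1f .
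\end{equation}
\end{lemma}

\begin{proof}
We have $D_t=\partial_t+X\cdot\nabla$, where $X=-(\nabla\Psi)^{-1}\Psi_t$ is tangent to $\partial\disc$ and $J_t+\dv(JX)=0$. The expression in square brackets therefore equals
\[
Jf_{tt}+2JX\cdot\nabla f_t+(JX)_t\cdot\nabla f-\dv(S\nabla f),\qquad S=J\big((\nabla\Psi)^{-1}\sigma(\nabla\Psi)^{-T}-X\otimes X\big).
\]
The matrix $S$ annihilates the normal of $\partial\disc$. From $X^1=\ell_t/\varrho$ and \eqref{balance} we obtain
\[
JX^1=\delta\ell_t\in\cA,\qquad S^{11}=J(\sigma_{nn}-\ell_t^2)/\varrho^2=\delta B/\kappa\in\cA .
\]
So Lemma~\ref{calculus} applies to $JX$, $(JX)_t$ and $S$. It shows that $c=-\ell_t/(\varrho y)$ and $S^{11}/y^2=J(\Theta-c^2)$ are smooth on $\Gamma$, and it gives \eqref{box}.
\end{proof}

On $\Gamma$ we have $|I_x|^2=12\delta^2y^2$. Hence a state is taut if and only if $\min_\Gamma\Theta>0$, and slack if and only if $\min_\Gamma\Theta<0$. Both conditions are open.

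\begin{lemma}\label{oscillate}
Fix $\rr\in\cS$ and put $Pf=(1-Q)(f\NN)$ for $f\in\cA$. Suppose that $(\kappa\varrho)\circ f=w\circ w$, and let $T^k_\pm$ be the tensions for the velocity $\vv_k=E(k^{-1}\sin(kx)w,0)$. Then for all $g\in\cA$
\begin{equation}\label{gram}
\lim_{k\to\infty}\int_{-1}^1\kappa\,|I_x|\sum_\pm g(p_\pm)T^k_\pm\,dx=\langle Pf,Pg\rangle .
\end{equation}
Consequently, for each open arc of $\Gamma$, the velocities for which $\Theta$ does not vanish identically on that arc are dense in $T_\rr$.
\end{lemma}

\begin{proof}
Write $Pg=\dv(\tilde\sigma\nabla\rr)$. By Gauss quadrature and \eqref{spray}, the integral in \eqref{gram} is
\[
2\langle\rr_{tt},g\NN\rangle=2\langle\rr'',Pg\rangle=2\int_\Omega\tilde\sigma^{ij}\,\partial_i\vv_k\cdot\partial_j\vv_k .
\]
In the last step we integrated by parts and used the second derivative of the isometry constraint. Now $\partial_i\vv_k=\cos(kx)\,w\,n^i\NN/\varrho+O(1/k)$ uniformly. The limit is therefore
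\[
\int_\Omega\tilde\sigma_{nn}\,w^2/\varrho^2=\int_\disc(\NN\cdot Pg)\,w^2\,\delta/\kappa .
\]
Since $\NN\cdot Pg\in\cA$, we may replace $w^2$ by $\kappa\varrho f$. This gives $\langle f\NN,Pg\rangle=\langle Pf,Pg\rangle$.

Take $w\neq0$ supported in the arc, and $g=f$. Then $f\NN\notin T_\rr$, so the limit is positive. Hence, at some point of the arc, the quadratic form $\vv\mapsto\Theta$ is not zero. Its zero set is nowhere dense.
\end{proof}

\begin{proposition}\label{examples}
Taut states exist on every ellipse, and slack states exist on every sufficiently elongated ellipse.
\end{proposition}

\begin{proof}
Let $G$ be the standard inclusion, fix $\phi$, and take $\kappa\equiv\varepsilon$. The constructions of $E$, $M$ and $Q$ did not use the positivity of $\kappa$, so they depend smoothly on $\varepsilon\in\R$. At $\varepsilon=0$ the operator $Q$ projects onto $\cA\NN\oplus\kil$.

Let $\Omega=\{p\cdot\Sigma^{-1}p\le1\}$, and let $\vv=\hat k\times\rr$ be the velocity of a rotation about the third axis. As $\varepsilon\to0$ the acceleration \eqref{spray} converges smoothly to $-p=\dv\sigma_*$, where $\sigma_*=\frac12(1-p\cdot\Sigma^{-1}p)\Sigma$. Since $\Pi\psi_{yy}=0$ for Airy functions, $\Pi\sigma_{nn}$ depends only on $\dv\sigma$, and it does so continuously. Thus $\sigma_{nn}|_\Gamma$ converges smoothly to $\Pi(\sigma_*)_{nn}$, which is $1-x^2$ times a positive smooth function. The state is taut for small $\varepsilon>0$.

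Now let $\Omega$ have semi-axes $R$ and $1$, and take $\phi=0$, so that $\Psi=(Rx,y)$. The functions $f_\pm=1\pm y$ are positive on $\Gamma$. Since $Pf=-(1-Q)K(f,0)$, formula \eqref{Edef} shows that $-\varepsilon^{-1}Pf_\pm$ converges to the component orthogonal to $\kil$ of $V_0\pm V_1$, where $V_0=(x,0)$ and $V_1=(xy,-Rx^2/2)$. Hence
\[
\varepsilon^{-2}\langle Pf_+,Pf_-\rangle\to\dist(V_0,\kil)^2-\dist(V_1,\kil)^2\le C_1R-C_2R^3
\]
with $C_1,C_2>0$, because the second component of a Killing field is affine in $x$. For large $R$ and small $\varepsilon$, Lemma~\ref{oscillate} with $f=f_+$ and $g=f_-$ produces a negative tension.
\end{proof}

\subsection{Proof of Theorem~\ref{wellposed}}
We work in a small coordinate neighborhood $\mathcal U$ of a taut state. There $\lambda=\sqrt\Theta\in\cA$ is a smooth tame function of $u$. We first diagonalize the linearized equation.

\begin{lemma}\label{diagonal}
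There is a smooth tame family of isomorphisms $\iota(u)$, with smooth tame inverse, from the variations $\dot u$ of the state onto $\cA^2\oplus\kil^2$, such that
\begin{equation}\label{conj}
\iota\,dF+d\iota[F]=\cG\iota,\qquad\cG=-\operatorname{diag}\big((c-\lambda)\circ\cD,\ (c+\lambda)\circ\cD,\ 0,\ 0\big)+\Op^0 .
\end{equation}
\end{lemma}

\begin{proof}
A variation $\zz=E\zeta$ of a solution, with $\zeta=(w,\xi)$, satisfies $D_t^2\zz-\dv(\sigma\nabla\zz)=\dv(\dot\sigma\nabla\rr)$. The right side is orthogonal to $T_\rr$. Therefore $E^*$ annihilates the expression \eqref{box}, taken componentwise with $f=\zz$.

The operators $E_t$ and $E_{tt}$ have order zero, by the explicit form of $K$. Since $K$ has order $-1$, Lemma~\ref{calculus}(a) gives
\[
\zz_{tt}\equiv E\zeta_{tt},\qquad\cD\zz_t\equiv\NN\,\cD w_t,\qquad\cD^2\zz\equiv\NN\,\cD^2w,
\]
where $\equiv$ means equality up to $\Op^0\zeta_t+\Op^1\zeta$. Moreover $E^*(f\NN)=(f,0)+\Op^{-1}f$. The coefficient of $\zeta_{tt}$ in the resulting equation is $M$. Applying $M^{-1}=M_0^{-1}+\Op^{-1}$, we obtain
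\[
w_{tt}+2c\circ\cD w_t+(c\circ c-\lambda\circ\lambda)\circ\cD^2w\equiv0,\qquad\xi_{tt}\equiv0 .
\]
Put $Y_\pm=w_t+(c\pm\lambda)\circ\Lambda w$. Then $\partial_tY_\pm+(c\mp\lambda)\circ\cD Y_\pm\equiv0$. Since $Y_+-Y_-=2\lambda\circ\Lambda w$, we recover $w$ from $Y_\pm$ by an operator of order $-1$, and $w_t$ by one of order zero. By Proposition~\ref{tangent}, $\dot u\mapsto(\zeta,\zeta_t)$ is a triangular tame isomorphism. Hence $\iota\dot u=(Y_+,Y_-,\xi,\xi_t)$ has the required properties.
\end{proof}

\begin{lemma}\label{linear}
Let $|\varepsilon|<1$, let $u\colon[0,1]\to\mathcal U$ be any smooth curve, and let $f$ and $Y_0$ be smooth. Then
\[
Y_t=\varepsilon\cG(u)Y+f,\qquad Y(0)=Y_0
\]
has a unique smooth solution, which is a smooth tame function of $(\varepsilon,u,f,Y_0)$.
\end{lemma}

\begin{proof}
For $g=c\pm\lambda$ and $w\in\cA$ we have
\[
\Lambda^m(g\circ\cD w)=g\circ\cD\Lambda^mw+\sum_{j<m}\Lambda^j[\cD,g\circ]\Lambda^{m-1-j}\cD w .
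\]
By Lemma~\ref{calculus}(a) and \eqref{interp}, the sum is bounded in $L^2$ by $C(\|w\|_m+|u|_{m+s}\|w\|_0)$. The symmetric part of $g\circ\cD$ is $-\frac12[\cD,g\circ]$, which is bounded on $L^2$. Thus there is an $m_0$ such that for $m\ge m_0$
\begin{equation}\label{energy}
\tfrac{d}{dt}\|Y\|_m\le C_m\big(\|Y\|_m+|u|_{m+s}\|Y\|_0+\|f\|_m\big).
\end{equation}
We may assume that $|u|_{m_0+s}$ is bounded on $\mathcal U$. Apply Gronwall's inequality, first for $m_0$ and then for $m$. With suprema over $t$ understood, we get
\[
\|Y\|_m\le C_m\Big(\|Y_0\|_m+\|f\|_m+|u|_{m+s}\big(\|Y_0\|_{m_0}+\|f\|_{m_0}\big)\Big).
\]
The same bounds hold for the Galerkin approximations given by the spectral projections of $\Delta$, which yields existence. Uniqueness and continuous dependence follow by estimating differences. Each time derivative is expressed by the equation at the cost of a fixed number of derivatives in space. So the solution operator is tame, and hence smooth tame.
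\end{proof}

\begin{proof}[Proof of Theorem~\ref{wellposed}]
We use the Nash--Moser implicit function theorem with quadratic error~\cite[III.3.3.1]{Ham}, which states the following. Let $\mathcal P(a,u)$ be a smooth tame map between tame Fr\'echet spaces with $\mathcal P(\bar a,\bar u)=0$. Suppose that near $(\bar a,\bar u)$ there are a smooth tame linear family $V$ and a smooth tame bilinear family $\mathcal R$ with $d_u\mathcal P\,Vf=f+\mathcal R\{\mathcal P,f\}$. Then $\mathcal P(a,u)=0$ has a smooth tame solution $u=u(a)$ for $a$ near $\bar a$.

As in Robbin's proof of the existence theorem for ODEs~\cite{Rob}, we treat the time of existence as a parameter. For $a=(\varepsilon,u_0)$ and $u\in C^\infty([0,1],\mathcal U)$ put
\[
\mathcal P(a,u)=\big(u_t-\varepsilon F(u),\ u(0)-u_0\big).
\]
This vanishes for $\varepsilon=0$ and $u\equiv u_0$. If $Y=\iota(u)\dot u$, then \eqref{conj} gives
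\begin{equation}\label{quaderror}
\iota\big(\dot u_t-\varepsilon\,dF\,\dot u\big)=Y_t-\varepsilon\cG Y-d\iota[u_t-\varepsilon F(u)]\,\dot u .
\end{equation}
Let $V(f,f_0)=\iota^{-1}Y$, where $Y$ is the solution from Lemma~\ref{linear} with source $\iota f$ and initial value $\iota f_0$. The last term of \eqref{quaderror} is bilinear in $\mathcal P$ and $(f,f_0)$, so the theorem applies. For small $T>0$ and $\varepsilon=\pm T$, the curves $u(t/\varepsilon)$ join to form a smooth integral curve of $F$ on $[-T,T]$. It is a smooth tame function of $u_0$.

Suppose that a second smooth solution of \eqref{main} has the same state as $u$ at some time. For nearby times it is an integral curve $u+\dot u$ of $F$, and $\dot u_t=dF(u)\dot u+R$. Taylor's formula and interpolation give, for each $j$,
\[
|R|_j\le C|\dot u|_{j+s}^2\le C|\dot u|_0|\dot u|_{2j+2s}\le C|\dot u|_0,
\]
with constants that depend on the two solutions. For large $m$ we have $|\dot u|_0\le C\|\iota\dot u\|_m$, and hence $\|\iota R\|_m\le C\|\iota\dot u\|_m$. By \eqref{quaderror}, \eqref{energy} and Gronwall's inequality, $\dot u=0$ for nearby times. Thus the set of times at which the states agree is open and closed. The stress is unique by Proposition~\ref{stress}.
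\end{proof}

\subsection{Proof of Theorem~\ref{illposed}}
By Lemma~\ref{oscillate}, the slack states that have a ruling with $T_+T_-\ne0$ and $\min T_\pm<0$ are open and dense among all slack states. As $T\cS$ is second countable, it suffices to work in a small neighborhood $\mathcal U$ of one of them. Let $p_0$ be the midpoint of that ruling, and assume that $T_+<0$ there; the other case is the same.

Along a solution we relabel the rulings by $\theta=\int\kappa\,dx$, with $\theta=0$ on the ruling through $p_0$. Then \eqref{rolling} and \eqref{balance} hold with $\kappa=1$ and $\varrho=-\ell_\theta$. In $\ell=p\cdot n(\phi)-\varpi$ we now regard $X=(\phi,\varpi)$ as two unknown functions of $(t,\theta)$. Define $\Phi\in\kil^*$ by $\Phi(\xi)=\int_{I_\theta}\xi\cdot\sigma n$, and put
\[
\zeta=(X_t,X_\theta),\qquad Z=(X,\ \rh,\ \rh_t,\ A,\ n\cdot\nabla B,\ \Phi).
\]
Both take values in finite-dimensional spaces. Let $\mathcal O$ be the open set of values $(Z,\zeta)$ for which the line meets the interior of $\Omega$, $\varrho>0$ on the chord, and $T_+T_-\neq0$. The next proof shows that the last condition depends only on $Z$.

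\begin{lemma}\label{local}
Along any smooth solution, $Z_\theta$ is given by a fixed smooth function of $(Z,\zeta)\in\mathcal O$. So are the values at $p=p_\pm$ of
\begin{equation}\label{localwave}
\ell_{tt}+\frac{2\ell_t}{\varrho}\,\ell_{t\theta}+\frac{\ell_t^2-T_\pm}{\varrho^2}\,\ell_{\theta\theta}.
\end{equation}
\end{lemma}

\begin{proof}
The divergence theorem gives $\Phi_\theta(\xi)=\int_{I_\theta}\varrho A\cdot\xi$. For affine $f$, Gauss quadrature gives $\Phi(fn-\ell\nabla f)=\frac12|I_\theta|\sum_\pm f(p_\pm)T_\pm$. So $T_\pm$ are functions of $Z$. The affine function $B$ is a function of $(Z,\zeta)$, since it is determined by $n\cdot\nabla B$ and by its values $(T_\pm-\ell_t^2)/\varrho$ at $p_\pm$. Hence $\rh_{tt}$ and $\NN_{tt}$ are such functions too. Differentiating \eqref{rolling}, we find $\rh_{t\theta}=\ell_t\NN+\ell\NN_t$ and
\[
(A_\theta-Bn)^i\rr_i+(B_\theta+A\cdot n)\NN=\ell_{tt}\NN+2\ell_t\NN_t+\ell\NN_{tt}.
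\]
The tangential part determines $A_\theta$. Applying $n\cdot\nabla$ to the normal part determines $(n\cdot\nabla B)_\theta$, because $n\cdot\nabla\ell_{tt}=-\phi_t^2$. Finally evaluate the normal part at $p_\pm$, and compute $B_\theta$ there by differentiating $B=(T_\pm-\ell_t^2)/\varrho$ along $p_\pm(\theta)$. The terms with second derivatives of $X$ are those in \eqref{localwave}.
\end{proof}

Put $l_\pm(\dot\phi,\dot\varpi)=\dot\phi\,p_\pm\cdot\tau-\dot\varpi$. These are the linearizations of $\ell$ at the two Gauss points, and they are independent. The lemma thus gives a system
\begin{equation}\label{system}
\zeta_t+\mathbb A(Z,\zeta)\zeta_\theta=f_1(Z,\zeta),\qquad Z_\theta=f_2(Z,\zeta).
\end{equation}
Each Gauss point $p_\pm$ contributes two distinct eigenvalues $\omega,\omega'$ of $\mathbb A$, the roots of $(\varrho\omega-\ell_t)^2=T_\pm$. The characteristic component of $\partial_\theta^m\zeta$ that belongs to $\omega$ is
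\[
g_m=l_\pm(\partial_\theta^mX_t)+\omega'\,l_\pm(\partial_\theta^{m+1}X).
\]

\begin{proof}[Proof of Theorem~\ref{illposed}]
Exhaust $\mathcal O$ by compact sets $\mathcal O_k$. Let $\mathcal F_k\subset\mathcal U$ be the set of data with a smooth solution such that, on $[0,1/k]\times[-1/k,1/k]$, the function $(Z,\zeta)$ takes values in $\mathcal O_k$ and has $C^1$-norm at most $k$. Every solvable datum lies in $\mathcal F_k$ for all large $k$. We fix a large $k$ and show that $\mathcal F_k$ is nowhere dense.

For these solutions \eqref{system} and the Moser inequalities give, on any subinterval $\mathcal I$,
\begin{equation}\label{transport}
\|(\partial_t+\omega\partial_\theta)g_m\|_{L^2(\mathcal I)}\le C(k,m,\mathcal I)\big(1+\|\zeta\|_{H^m(\mathcal I)}\big).
\end{equation}
If $\im\omega>0$ and $g$ has compact support in $[0,1/k)\times(-1/k,1/k)$, we also have the identity
\begin{equation}\label{CR}
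\iint\frac{|g_t+\omega g_\theta|^2}{\im\omega}=\iint\Big(\frac{|g_t+\re\omega\,g_\theta|^2}{\im\omega}+\im\omega\,|g_\theta|^2\Big)+\im\int\bar gg_\theta\,d\theta\Big|_{t=0}.
\end{equation}
Indeed the cross term is $-2\im(\bar g_tg_\theta)$, whose integral in $\theta$ is $-\frac d{dt}\im\int\bar gg_\theta$.

We claim that $\zeta$ is bounded in $L^2_tH^m_\theta$ on a rectangle $[0,a_m]\times[-a_m,a_m]$, where $a_m$ depends only on $k$ and $m$, and the bound only on $k$, $m$ and an upper bound for $\|\zeta(0)\|_{H^m}$. This is clear for $m=1$. Assume it for $m-1$. For nonreal $\omega$, apply \eqref{CR} and \eqref{transport} to a cutoff of $g_{m-1}$. Since $g_m=\partial_\theta g_{m-1}+O(|\partial_\theta^{m-1}\zeta|)$, this bounds $g_m$ in $L^2$ on a smaller rectangle. The components with real $\omega$, if there are any, then solve the transport equations \eqref{transport} with sources that are controlled by these components and by known terms. The energy estimate on a trapezoid and Gronwall's inequality complete the induction.

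Now let $g_m$ belong to $p_+$ and to the root with $\im\omega>0$. Apply \eqref{CR} to $\chi g_m$, where $\chi$ is a fixed real cutoff for the last rectangle, equal to one near the origin. We obtain
\begin{equation}\label{constraint}
\im\int\chi^2\,\bar g_m\,\partial_\theta g_m\,d\theta\Big|_{t=0}\le C\big(k,m,\|\zeta(0)\|_{H^m}\big),
\end{equation}
where $C$ may be taken continuous in its last argument. This inequality involves only the data. It therefore holds for all $m$ on the closure of $\mathcal F_k$ in $\mathcal U$, as do the bounds at $t=0$ in the definition of $\mathcal F_k$.

Suppose that this closure contains a neighborhood of some state. Perturb the functions $\varpi$ and $\varpi_t$ of that state within $0\le\theta\le1/k$, and integrate \eqref{rolling}. For perturbations that are small in $C^1$ the lines still foliate $\Omega$, and we obtain a state that depends continuously on the perturbation in the smooth topology. So there is an $m$ such that all perturbations that are small in $C^m$ stay in the neighborhood. Choose a nonzero $\psi\in C_c^\infty(0,1/k)$ on whose support $\chi(0,\cdot)=1$. For large $j$, add
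\[
j^{-m-5/4}\psi\sin\big(j\theta-\tfrac{(m+1)\pi}2\big)\ \text{ to }\varpi,\qquad -j^{-m-1/4}\psi\cos\big(j\theta-\tfrac{m\pi}2\big)\ \text{ to }\varpi_t .
\]
These perturbations tend to zero in $C^m$, and $\|\zeta(0)\|_{H^m}$ stays bounded. Up to terms that are bounded in $C^1$, we have $g_m=j^{-1/4}\psi\,(\cos j\theta-\bar\omega\sin j\theta)$. Here $\omega$ is bounded in $C^1$ and $\im\omega$ is bounded below. After integrating the cross terms by parts, the left side of \eqref{constraint} becomes
\[
j^{1/2}\int\psi^2\im\omega\,d\theta+O(1).
\]
This tends to infinity, which is a contradiction.
\end{proof}

\section{The waving of flags}\label{sec:flags}
In this final section we consider the model of \cite{BMP}, in which a straight edge is clamped to a pole. From now on $(u,v)$ are the coordinates of the unit square.

We recall the parametrization proved in \cite{BMP}. A \emph{regular upturned flag} is given by $\kappa\in C^0([0,1])$ and $\alpha\in C^1([0,1])$ with $\alpha(0)=0$, $\alpha(1)>0$ and $\max\{1-x,\alpha\}+(1-x)\alpha'>0$. The segments $u=x+\alpha(x)v$ foliate the square, with Jacobian $J=1+v\alpha'>0$. The flag is
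\[
\rr(u,v)=\et(x)+v\,\dd(x),\qquad\dd=\alpha\tg+\ee,\qquad\et'=\tg,\quad\tg'=\kappa\NN,\quad\ee'=-\alpha\kappa\NN,
\]
where $\NN=\tg\times\ee$, $\et(0)=0$, and $(\tg,\ee,\NN)=(\hat\imath,\hat\jmath,\hat k)$ at $x=0$. One has $\rr_u=\tg$ and $\rr_v=\ee$. On the pole $u=0$ this gives $\rr=v\hat\jmath$ and $\rr_u=\hat\imath$.

The affine isometries $\rh=\et+(u-x)\tg+v\ee$ satisfy $\rh_x=-\kappa\,\dd\times(\rh-\et)=\kappa\ell\NN$, with $\ell=u-x-\alpha v$. Thus \eqref{accel} holds with $\varrho=J$. By variation of constants, the tangent vectors are
\begin{equation}\label{flagtangent}
\dot\rr=-\int_0^x(\dot\kappa\,\dd+\kappa\dot\alpha\,\tg)(s)\times\big(\rr-\et(s)\big)\,ds,\qquad\dot\kappa\in C^0,\quad\dot\alpha\in C^1,\quad\dot\alpha(0)=0 .
\end{equation}

\begin{definition}
A \emph{flag geodesic} is a $C^2$ curve $[0,T]\ni t\mapsto(\kappa,\alpha)\in C^0\times C^1$ of regular upturned flags, none of which has an open planar part, such that $\rr_{tt}$ is $L^2$-orthogonal to all tangent vectors. It is \emph{smooth near the pole} if $\kappa$ and $\alpha$ are smooth on $[0,T]\times[0,x_0]$ for some $x_0>0$.
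\end{definition}

The absence of open planar parts is the standing assumption of \cite[Section 2]{BMP}.

\begin{theorem}[Nonexistence for flags]\label{flagthm}
\begin{enumerate}
\item[(a)] Along a flag geodesic that is smooth near the pole, the force $\iint\rr_{tt}$ is parallel to the pole and the torque $\iint\rr\times\rr_{tt}$ is zero, at every time.
\item[(b)] At every regular upturned flag there is a continuous quadratic form $\mathfrak q\not\equiv0$ in $(\dot\kappa,\dot\alpha)$ that vanishes on the initial velocities of all such geodesics. Hence there is no such geodesic for an open dense set of initial velocities.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of (a)]
Let $\FF(x)$ and $\MM(x)$ be the integrals of $\rr_{tt}$ and of $(\rr-\et(x))\times\rr_{tt}$ over the part of the square beyond the ruling $x$. With integrals taken along that ruling,
\[
\FF'=-\int J\rr_{tt}\,dv,\qquad\MM'=-\tg\times\FF-\dd\times\int vJ\rr_{tt}\,dv .
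\]
Orthogonality to \eqref{flagtangent} means that $\MM\cdot\dd=\kappa\,\MM\cdot\tg=0$. As $\{\kappa\ne0\}$ is dense, $\MM=m\NN$ for a function $m$. Differentiating $\MM\cdot\dd=0$ and using $\dd'=\alpha'\tg$, we get $\FF\cdot\NN=0$. Write $\FF=F_1\tg+F_2\ee$. Since $\NN'=-\kappa(\tg-\alpha\ee)$, the components $\FF'\cdot\NN$ and $\MM'\cdot(\tg-\alpha\ee)$ give
\begin{equation}\label{moments}
\int J\,\NN\cdot\rr_{tt}\,dv=-\kappa(F_1-\alpha F_2),\qquad\int vJ\,\NN\cdot\rr_{tt}\,dv=\kappa m .
\end{equation}

Decrease $x_0$ so that the rulings with $x\le x_0$ reach the top edge. We claim that $F_1$, $F_2$ and $m$ are smooth in $(t,x)$ for $x\le x_0$. By the equations for $\FF'$ and $\MM'$, they differ by smooth functions from $F_1(t,0)$, $F_2(t,0)$ and $m(t,0)-xF_2(t,0)$. By \eqref{moments}, $m$ and $F_1-\alpha F_2$ are smooth where $\kappa\ne0$. Using two nearby values of $x$ there, we see that $m(t,0)$ and $F_2(t,0)$ are smooth, and then so is $F_1(t,0)$.

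By \eqref{accel}, $J\,\NN\cdot\rr_{tt}=JB+\kappa\alpha_t^2v^2$ with $B$ affine in $v$. Let $S=J\tilde B+\alpha_t^2v^2$, where $\tilde B$ is the affine function of $v$ determined by
\[
\int_0^1S\,dv=-(F_1-\alpha F_2),\qquad\int_0^1vS\,dv=m .
\]
Then $S$ is smooth, and \eqref{moments} gives $B=\kappa\tilde B$. Since $\NN\cdot\rr_{uu}=\kappa/J$, we have near the pole
\begin{equation}\label{flagwave}
\NN\cdot(\rr_{tt}-S\rr_{uu})=0 .
\end{equation}
It suffices to show that $S=0$ on the pole, for then $F_1=m=0$ at $x=0$.

Suppose that $S(t_0,0,v_0)\ne0$. By continuity we may assume that $0<t_0<T$. The height $h=\rr\cdot\hat k$ vanishes with its gradient on the pole. From $h_{uv}=-\alpha h_{uu}$ we get $h_v=-\alpha h_u+\int_0^u\alpha_uh_u$. The component of $\NN$ orthogonal to $\hat k$ has length $(h_u^2+h_v^2)^{1/2}$. So on the line $v=v_0$, near the pole, \eqref{flagwave} implies
\begin{equation}\label{ucp}
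|h_{tt}-Sh_{uu}|\le C\Big(|h_u|+\int_0^u|h_u|\Big).
\end{equation}

Extend $h$ by zero and $S$ smoothly to $u<0$, and let $\psi=-u-(t-t_0)^2$. At $(t_0,0)$ the level curve of $\psi$ is noncharacteristic for $\partial_t^2-S\partial_u^2$, and the characteristic roots are simple for either sign of $S$. The curve is therefore strongly pseudoconvex, and Carleman's estimate holds~\cite[Sections 28.2--28.3]{Hor}: for $\varphi=e^{a\psi}$ with $a$ large and fixed, all large $s$, and all $f\in H^2$ supported near $(t_0,0)$,
\[
s\,\|e^{s\varphi}f_u\|_{L^2}^2\le C\,\|e^{s\varphi}(f_{tt}-Sf_{uu})\|_{L^2}^2 .
\]
Take $f=\chi(\psi)h$, where $\chi=1$ on $[-\varepsilon,\infty)$ and $\chi=0$ on $(-\infty,-2\varepsilon]$. As $\varphi$ decreases in $u$, we have $e^{s\varphi}\int_0^u|h_u|\le\int_0^ue^{s\varphi}|h_u|$. By \eqref{ucp}, the contribution of $\{\psi\ge-\varepsilon\}$ to the right side can be absorbed for large $s$. The rest is at most $C\exp(2se^{-a\varepsilon})$. Letting $s\to\infty$ gives $h_u=0$ on $\{\psi>-\varepsilon\}$. But $h_{uu}=\kappa\,\NN\cdot\hat k/J$, so $\kappa(t_0,\cdot)$ vanishes on an interval. This is a contradiction.
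\end{proof}

\begin{proof}[Proof of (b)]
Fix a flag $\rr$, and let $Q$ be the orthogonal projection onto the $L^2$-closure of its tangent space. Put
\[
\mathbf g=\hat\imath-\alpha'(0)\,\hat k\times\rr,\qquad\ff=(1-Q)\mathbf g,\qquad\mathfrak q(\dot\kappa,\dot\alpha)=\langle\rr'',\ff\rangle,
\]
where $\rr''$ is the second derivative along the line $(\kappa+t\dot\kappa,\alpha+t\dot\alpha)$. By \eqref{accel}, $\mathfrak q$ is a continuous quadratic form. For a geodesic with this initial velocity, $\rr_{tt}-\rr''$ is tangent and $Q\rr_{tt}=0$. Hence $\mathfrak q=\langle\rr_{tt},\mathbf g\rangle$, which is zero by (a).

Next, $\ff\ne0$. Indeed, a tangent vector $\zz$ vanishes on the pole and has $\zz_u\cdot\rr_u=0$, so that $\zz\cdot\rr_u=\int_0^u\zz\cdot\rr_{uu}$. This identity is preserved under $L^2$ limits. It fails for $\mathbf g$, because $\mathbf g\cdot\rr_u=1+\alpha'(0)v>0$ on the pole.

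It remains to show that $\mathfrak q\not\equiv0$. Take $\dot\alpha=0$ and differentiate \eqref{flagtangent} once more. Bending along a ruling rotates everything beyond it, and so
\[
\rr''=2\iint_{0<s<s'<x}\dot\kappa(s)\dot\kappa(s')\,\dd(s)\times\Big(\dd(s')\times\big(\rr-\et(s')\big)\Big)\,ds\,ds' .
\]
Let $\mathbf Y(s')$ be the integral of $\big(\dd(s')\times(\rr-\et(s'))\big)\times\ff$ over the part of the square beyond the ruling $s'$. Then
\[
\mathfrak q(\dot\kappa,0)=2\iint_{s<s'}\dot\kappa(s)\dot\kappa(s')\,\dd(s)\cdot\mathbf Y(s')\,ds\,ds' .
\]
The factor $\dd(s')\times(\rr-\et(s'))$ vanishes on the ruling $s'$. Hence $\mathbf Y$ is $C^1$ and may be differentiated under the integral sign. If $\mathfrak q\equiv0$, then $\dd(s)\cdot\mathbf Y(s')=0$ for $s\le s'$, and both partial derivatives of this kernel vanish at $s=s'=0$. There $\dd=\hat\jmath$ and $\tg=\hat\imath$, and the Jacobi identity gives
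\[
0=\dd\cdot\mathbf Y'-\dd'\cdot\mathbf Y=\big\langle\ff,\ \alpha'(0)(\dd\times\tg)\times\rr-\dd\times(\dd\times\tg)\big\rangle=\langle\ff,\mathbf g\rangle=\langle\ff,\ff\rangle .
\]
This contradicts $\ff\neq0$.
\end{proof}

\begin{remark}[The role of the pole]
By continuity, $\mathfrak q(\dot\kappa,0)\ne0$ for some $\dot\kappa\in C_c^\infty(0,1)$. Thus nonexistence occurs even for smooth $\dot\kappa$ and velocities that vanish near the pole. The obstruction is that the clamp prescribes two boundary conditions for the second order equation \eqref{flagwave}. There is no conflict with the existence theorem for whips in \cite{Pre}, where the direction at the fixed end is left free.
\end{remark}

\end{document}
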